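\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\MM}{{\mathbf M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{remark}[theo]{Remark}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Phase Retrieval from Local Quantum Measurements]{Almost Everywhere Phase Retrieval from Local Quantum Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
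A pure state of $n$ particles with $q$ levels each is a unit vector in $\C^d$, where $d=q^n$. Its $k$-body reduced density matrices amount to $N=\sum_{j\le k}\binom nj(q^2-1)^j$ quadratic measurements. We study the least $k$ for which they determine almost every pure state, a problem that goes back to Linden and Wootters. For qubits, counting parameters gives a lower bound of about $0.189n$, while the known upper bounds are about $n/2$. We prove that the count is sharp. For fixed $q$ and $\eps>0$ and large $n$, the condition $N\ge(2+\eps)d$ gives almost everywhere phase retrieval, whereas $N\ge 2d$ is necessary. This determines the least $k$ to within one for all large $n$, and exactly for all $n$ outside a set of density zero. We also show that, after increasing $k$ by $o(n)$, a random pure state is with high probability the unique ground state of a gapped $k$-local Hamiltonian. It is then determined by its reduced density matrices among all mixed states as well.
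\end{abstract}
\maketitle

\section{Introduction}

\subsection{Problem Setup}
In generalized phase retrieval one is given Hermitian $d\times d$ matrices $\A=(A_j)_{j=1}^N$ and tries to recover $x\in\C^d$ from
\[
\MM_\A(x)=(x^*A_1x,\dots,x^*A_Nx)\in\R^N .
\]
In quantum tomography, $x$ is a pure state and the $A_j$ are observables. We use the following notion from Huang, Rong, Wang and Xu \cite{HRWX}.

\begin{defi}{\rm
The family $\A$ is {\em phase retrievable almost everywhere (PR-ae)} if, for almost every $x\in\C^d$, the only solutions $y$ of $\MM_\A(y)=\MM_\A(x)$ are the unimodular multiples of $x$.}
\end{defi}

A generic family of $2d$ matrices is PR-ae \cite{BCE,HRWX}. The natural observables of a many-body system, however, are far from generic. Fix an integer $q\ge2$, and put $\cH_n=(\C^q)^{\otimes n}$ and $d=q^n$. An operator on $\cH_n$ is {\em $k$-local} if it is a sum of operators each acting on at most $k$ tensor factors. A Hermitian $k$-local operator is called a {\em $k$-local Hamiltonian}. These form a real vector space of dimension
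\[
N(n,k)=\sum_{j=0}^k\binom nj(q^2-1)^j .
\]
Let $\A(n,k)$ be any basis of this space. For $q=2$ one may take the products of at most $k$ Pauli matrices. Knowing $\MM_{\A(n,k)}(x)$ is the same as knowing all $k$-body reduced density matrices, or {\em marginals}, of $xx^*$. We address the following question:
\begin{itemize}
\item {\em What is the least $k$ for which $\A(n,k)$ is PR-ae? How large must $k$ be if mixed states are also allowed as competitors?}
\end{itemize}

\subsection{Related Work}
Linden, Popescu and Wootters \cite{LPW} proved that almost every pure state of three qubits is determined by its two-body marginals. Linden and Wootters \cite{LW} asked what fraction $k/n$ is needed for large $n$. They showed that about $2/3$ suffices, and obtained the lower bound $0.189$ for qubits by counting parameters. Jones and Linden \cite{JL} reduced the upper bound to just over $n/2$ particles. These upper bounds give uniqueness among all states, pure or mixed. Related results for three and four parties are in \cite{Dio,Chen,WHG}. To our knowledge, no fraction below $1/2$ was known to suffice, even among pure states.

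It is also stated in \cite{JL} that fewer than half of the particles are insufficient. This agrees with the parameter count when $q$ is very large compared with $n$. Our results show that the behavior for fixed $q$ and large $n$ is different.

On the side of phase retrieval, Xu \cite{Xu} recently proved that $2d-1$ positive semidefinite measurements are never PR-ae. His argument shows that $N(n,k)\ge2d$ is necessary in our problem. The sufficiency results of \cite{BCE,HRWX} concern generic measurements, and compressed sensing results such as \cite{GLFBE} use Pauli operators drawn uniformly from all weights. Neither applies to the fixed family $\A(n,k)$.

\subsection{Our Contribution}
We show that local measurements asymptotically attain the bound $2d$ of generic measurements.

\begin{theo}\label{th:main}
Fix $q\ge2$ and $\eps>0$. If $n$ is sufficiently large and
\[
N(n,k)\ge(2+\eps)d,
\]
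then $\A(n,k)$ is PR-ae. Moreover, the unique ground states of $k$-local Hamiltonians contain a nonempty open subset of the unit sphere.
\end{theo}

Let $k_*(n)$ be the least $k$ for which $\A(n,k)$ is PR-ae, and let $k_0(n)$ be the least $k$ with $N(n,k)\ge2q^n$. Put
\[
h_q(p)=-p\log p-(1-p)\log(1-p)+p\log(q^2-1),
\]
and let $\alpha\in(0,1/2)$ be the solution of $h_q(\alpha)=\log q$. For qubits, $\alpha=0.18928\ldots$.

\begin{theo}\label{th:exact}
Fix $q\ge2$. For all large $n$,
\[
k_0(n)\le k_*(n)\le k_0(n)+1,
\]
and $k_*(n)=k_0(n)$ for all $n$ outside a set of density zero. In particular, $k_*(n)=\alpha n+O(\log n)$.
\end{theo}

The same fraction $\alpha$ governs uniqueness among mixed states.

\begin{theo}\label{th:mixed}
For each $q\ge2$ there is a constant $C$ with the following property. Let $n$ be large, let $k\ge\alpha n+C\sqrt n\log^2n$, and let $x$ be a uniformly random unit vector in $\cH_n$. With probability at least $1-e^{-n}$, there is a $k$-local Hamiltonian $H$ such that
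\[
Hx=0,\qquad \|H-(I-xx^*)\|\le C/n
\]
in operator norm. In that case $xx^*$ is the only density matrix with the $k$-body marginals of $x$.
\end{theo}

For $k<k_0(n)$, almost every pure state shares its marginals with another pure state (see Section 4). So $\alpha$ cannot be lowered in Theorem \ref{th:mixed}.

In Section 2 we give a criterion for the PR-ae property and show how to lift it from a subspace. Section 3 contains the main technical result, which permits such a lifting from a stabilizer subspace whenever the count of measurements has a little room. In Section 4 we construct a chain of subspaces with this room at every step, and prove Theorems \ref{th:main} and \ref{th:exact}. Section 5 proves Theorem \ref{th:mixed} by a separate probabilistic argument.

\section{Preliminary Results on Almost Everywhere Phase Retrieval}

\subsection{Previous results and notation}
For a space $E$ of column vectors, $E^*=\{x^*:x\in E\}$ is the corresponding space of row vectors. A property holds for {\em generic} $(x,z)\in E\times E^*$ if it holds on a nonempty Zariski open set. It then holds at $(x,x^*)$ for almost every $x\in E$. Constants may depend on $q$ and on any other parameter declared to be fixed.

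We use two known facts.

\begin{theo}[{\cite[Section 2]{Xu}}]\label{th:xu}
Let $M$ be a compact connected real-analytic manifold without boundary, of dimension $m\ge1$, and let $f:M\to\R^m$ be real-analytic. Then the set of $x$ with $f^{-1}(f(x))=\{x\}$ has measure zero.
\end{theo}

\begin{lem}[see \cite{Fla}]\label{lem:flanders}
Let $T(u)$ be a linear map between finite-dimensional complex spaces that depends linearly on $u$. If its rank is maximal at $u_0$, then $T(u)\ker T(u_0)\subset\operatorname{im}T(u_0)$ for all $u$.
\end{lem}

Indeed, otherwise $T(u_0+tu)$ would have larger rank for small $t\ne0$.

\subsection{Preliminary results}
An {\em operator system} on $E$ is a complex space $\cL$ of operators that contains $I$ and is closed under adjoints. We write $\cL_h$ for its Hermitian part. A {\em flex} of $\cL$ at $(x,z)\in E\times E^*$ is a pair $(x',z')\in E\times E^*$ with
\begin{equation}\label{eq:flex}
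z'Ax+zAx'=0\qquad\text{for all }A\in\cL .
\end{equation}
The multiples of $(x,-z)$ are the {\em trivial} flexes. We call $x\ne0$ {\em rigid} if every flex at $(x,x^*)$ is trivial. The kernel of $A\mapsto(Ax,x^*A)$ on $\cL$ is the complexification of the kernel of $A\mapsto Ax$ on $\cL_h$. Hence
\[
\dim_\R(\cL_hx)\le2\dim E-1,
\]
with equality exactly when $x$ is rigid.

\begin{defi}{\rm
A vector $x$ is {\em certified} for $\cL$ if it is rigid and some positive semidefinite $\Omega\in\cL$ has kernel $\C x$.}
\end{defi}

The next lemma adapts Connelly's stress matrix argument for global rigidity \cite{Con}; see also \cite{GHT}.

\begin{lem}\label{lem:crit}
The certified vectors form an open set. If this set is nonempty, then any basis $\A$ of $\cL_h$ is PR-ae.
\end{lem}

\begin{proof}
Put $e=\dim E$, and let $x_0$ be certified by $\Omega$. The rank of $A\mapsto Ax$ on $\cL_h$ is maximal at $x_0$. By Cramer's rule there is a real rational map $x\mapsto\Omega(x)\in\cL_h$, defined at $x_0$, with $\Omega(x)x=0$ and $\Omega(x_0)=\Omega$. For $x$ near $x_0$, the vector $x$ is rigid and $\Omega(x)$ has $e-1$ positive eigenvalues. This proves openness. Since the relevant minors are not identically zero, almost every $x$ is rigid and satisfies $\ker\Omega(x)=\C x$.

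The complex Zariski closure $Y$ of the image of $\MM_\A$ is irreducible of dimension $2e-1$. For almost every $x$, the point $\MM_\A(x)$ is a smooth point of $Y$, and the Jacobian at $x$ spans the tangent space there. Suppose $\MM_\A(y)=\MM_\A(x)$. Then the range of the Jacobian at $y$ lies in the range of the Jacobian at $x$. An element $A\in\cL_h$, viewed as a linear functional on the measurements, annihilates the range at $y$ exactly when $Ay=0$. Thus $\Omega(x)y=0$, and $y\in\C x$. Finally $\|y\|=\|x\|$, because $I\in\cL$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $\cL$ be an operator system on $E$ containing the orthogonal projection $\Pi$ onto a subspace $E_0$. Assume that
\begin{itemize}
\item[\rm(i)] the compression $\Pi\cL\Pi$, acting on $E_0$, has a certified vector;
\item[\rm(ii)] at a generic pair in $E_0\times E_0^*$, every flex of $\cL$ lies in $E_0\times E_0^*$.
\end{itemize}
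Then $\cL$ has a certified vector.
\end{lem}

\begin{proof}
By openness, we can choose $x\in E_0$ that is certified for the compression and such that (ii) holds at $(x,x^*)$. Then $x$ is rigid for $\cL$. Choose $A\in\cL_h$ whose compression certifies $x$, so that $Ax\perp E_0$. With $x_t=x-tAx$ we have
\[
(I-\Pi+tA)x_t=-t^2A^2x .
\]
The map $C\mapsto Cx_t$ on $\cL_h$ has constant rank near $t=0$. Hence there is $C_t\in\cL_h$ with $\|C_t\|=O(t^2)$ such that $\Omega_t=I-\Pi+tA-C_t$ annihilates $x_t$. On the hyperplane $x^\perp=(E_0\cap x^\perp)\oplus E_0^\perp$, the form $\Omega_t$ has the block matrix
\[
\begin{pmatrix}tA_0+O(t^2)&O(t)\\ O(t)&I+O(t)\end{pmatrix},
\]
where $A_0$ is positive definite. This matrix is positive definite for small $t>0$. So $\Omega_t$ is positive semidefinite with kernel $\C x_t$, and $x_t$ is rigid.
\end{proof}

\section{Almost Everywhere Phase Retrieval and Stabilizer Subspaces}

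\subsection{Background on Weyl operators}
We recall the stabilizer formalism of quantum coding theory (see \cite{CRSS} for qubits). Define $Xe_j=e_{j+1}$ and $Ze_j=e^{2\pi ij/q}e_j$ for $j\in\Z_q$. For $a=((a_i',a_i''))_{i=1}^n$ in $G_n=(\Z_q^2)^n$, put $P_a=\bigotimes_iX^{a_i'}Z^{a_i''}$. These $d^2$ unitaries are orthogonal in the trace inner product. The product $P_aP_b$ is a unimodular multiple of $P_{a+b}$, and
\[
P_aP_b=\chi(a,b)P_bP_a
\]
for a nondegenerate alternating bicharacter $\chi$. The {\em weight} $|a|$ is the number of $i$ with $(a_i',a_i'')\ne0$. The ball $B(n,k)=\{a:|a|\le k\}$ has $N(n,k)$ elements. The corresponding $P_a$ span the operator system $\cL(n,k)$ of $k$-local operators.

For a subgroup $S$, let $S^\perp=\{a:\chi(a,s)=1\text{ for all }s\in S\}$. It has index $|S|$, and $S^{\perp\perp}=S$. We call $S$ {\em isotropic} if $S\subset S^\perp$. In that case the $P_s$, $s\in S$, have $|S|$ joint eigenspaces, each of dimension $D=d/|S|$. We call them the {\em $S$-eigenspaces}. The group $G_n/S^\perp$ permutes them simply transitively.

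The projection onto an $S$-eigenspace is a combination of the $P_s$. So the restrictions of the $P_b$, $b\in S^\perp$, to that eigenspace are orthogonal for different classes modulo $S$, and agree up to a phase within a class. If $\Pi$ projects onto a $u$-dimensional subspace of an $S$-eigenspace, Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\sum_{b\in S^\perp/S}|\tr(\Pi P_b)|^2\le Du .
\end{equation}

For $Q\subset G_n$, let $\cK_Q$ be the span of $\{P_a:a\in Q\}$, and put $r_Q(b)=|Q\cap(Q+b)|$. For a subspace $W$ with orthogonal projection $\Pi$, put
\[
\rho_Q(W)=\dim(\cK_Q\Pi),\qquad \rho_Q(W^*)=\dim(\Pi\cK_Q).
\]

\begin{lem}\label{lem:rank}
If $Q\neq\emptyset$ and $u=\dim W>0$, then both $\rho_Q(W)$ and $\rho_Q(W^*)$ are at least
\[
\frac{|Q|^2u^2}{\sum_br_Q(b)|\tr(\Pi P_b)|^2}.
\]
\end{lem}

\begin{proof}
A nonzero positive semidefinite matrix $M$ has rank at least $(\tr M)^2/\tr M^2$. Apply this to the Gram matrices of $(P_a\Pi)_{a\in Q}$ and $(\Pi P_a)_{a\in Q}$.
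\end{proof}

\subsection{Counting estimates}
For $k\le n/2$ we have the standard bounds
\begin{equation}\label{eq:entropy}
\frac{e^{nh_q(k/n)}}{n+1}\le N(n,k)\le e^{nh_q(k/n)} .
\end{equation}
They give $k_0(n)=\alpha n+O(\log n)$. Put $\lambda=(q^2-1)(1-\alpha)/\alpha>3$. If $k/n\to\alpha$, the terms of $N(n,k)$ decrease geometrically from the top one, so $N(n,k)\sim\binom nk(q^2-1)^k/(1-\lambda^{-1})$. Therefore, for fixed integers $m$ and $i$,
\begin{equation}\label{eq:ratio}
\frac{N(n-m,k-i)}{N(n,k)}\longrightarrow(1-\alpha)^m\lambda^{-i}.
\end{equation}

For $0<p\le1/2$, let $\mu_p$ be the product measure under which each coordinate is $0$ with probability $1-p$ and takes each other value with probability $p'=p/(q^2-1)$. By \eqref{eq:ratio}, the fraction of $B(n,k)$ with a prescribed restriction $a$ to $m$ fixed coordinates tends to $\mu_\alpha(a)$.

In one coordinate, every nontrivial character has mean $\theta(p)$, and for every $b\ne0$ we have $\sum_a\sqrt{\mu_p(a)\mu_p(a+b)}=\beta(p)$, where
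\begin{equation}\label{eq:thetabeta}
\theta(p)=1-p-p',\qquad\beta(p)=1-\bigl(\sqrt{1-p}-\sqrt{p'}\bigr)^2 .
\end{equation}

\begin{lem}\label{lem:count}
There is $\vartheta=\vartheta(q)\in(0,1)$ with the following property. Let $\alpha/2\le k/n\le1/2$, $B=B(n,k)$ and $N=|B|$.
\begin{itemize}
\item[\rm(A)] For all $s\in G_n$, we have $\bigl|\sum_{a\in B}\chi(a,s)\bigr|\le(n+1)^2N\vartheta^{|s|}$.
\item[\rm(B)] For every subgroup $S$, every coset $\Gamma$ of $S^\perp$ and every $b\in G_n$,
\[
r_{B\cap\Gamma}(b)\le\frac{(n+1)N}{|S|}\sum_{s\in S}\vartheta^{\max(|b|,|s|)} .
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $\vartheta$ be the maximum of $\beta(p)$ and $1-p+p'$ over $p\in[\alpha/2,1/2]$. Now take $p=k/n$ and $t=p'/(1-p)<1$. By \eqref{eq:entropy}, every $a\in B$ satisfies
\[
\mu_p(a)\ge(1-p)^nt^k\ge\frac1{(n+1)N}.
\]

(A) The sum over $|a|=i$ is the coefficient of $y^i$ in $(1+(q^2-1)y)^{n-|s|}(1-y)^{|s|}$. For $i\le k$, Cauchy's estimate on $|y|=t$ bounds it by $t^{-k}(1-p)^{-n}(1-p+p')^{|s|}$. Sum over $i$.

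(B) Put $\phi(a)=\sqrt{\mu_p(a)\mu_p(a+b)}$. Then
\[
r_{B\cap\Gamma}(b)\le(n+1)N\sum_{a\in\Gamma}\phi(a)\le\frac{(n+1)N}{|S|}\sum_{s\in S}\Bigl|\sum_a\phi(a)\chi(a,s)\Bigr| .
\]
The inner sum is a product over the coordinates. The $i$th factor has modulus at most $\beta(p)$ if $b_i\ne0$. It equals $\theta(p)$ if $b_i=0\ne s_i$, and $1$ if $b_i=s_i=0$.
\end{proof}

We also need a variant of the random coding argument of \cite{CRSS}.

\begin{lem}\label{lem:code}
There is $c_0=c_0(q)>0$ such that, for large $n$, every isotropic $S_1\subset G_n$ with $|S_1|\le n$ lies in an isotropic $S$ satisfying
\[
|S|=e^{o(n)},\qquad |s|\ge c_0n\ \text{ on } S\setminus S_1,\qquad |b|\ge\sqrt n\ \text{ on }S^\perp\setminus S .
\]
\end{lem}

\begin{proof}
Start from $S_1$ and perform $t=\lceil\sqrt n\log^2n\rceil$ steps. In each step, adjoin to the current group $S'$ a uniformly random element $v$ of $S'^\perp$. The final group $S$ is isotropic and has order at most $nq^t$.

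If $b\notin S'$, then $\chi(b,v)=1$ with probability at most $1/2$. So a fixed $b$ lies in $S^\perp\setminus S$ with probability at most $2^{-t}$. There are only $e^{O(\sqrt n\log n)}$ elements of weight below $\sqrt n$. Hence the last condition holds with probability $1-o(1)$.

Each element of $S\setminus S_1$ has the form $jv+s'$ at some step, with $0<j<q$ and $s'\in S'$. The element $jv$ is uniform on $jS'^\perp$, which has order at least $|jG_n|/|S'|\ge4^n/|S'|$. Choose $c_0\in(0,1/2)$ with $h_q(c_0)\le\log2$. By \eqref{eq:entropy} and a union bound, the second condition fails with probability at most $e^{o(n)}2^{-n}$.
\end{proof}

\subsection{Absence of flexes}
Fix $m$, an isotropic subgroup $S_0\subset G_m$ and a nonempty set $\Lambda\subset G_m$. Assume that the elements of $\Lambda$ are distinct modulo $S_0$ and lie in a single coset of $S_0^\perp$, different from $S_0^\perp$. Regard $G_m$ as a subgroup of $G_n$, supported on the first $m$ coordinates.

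Let $E\subset\cH_n$ be an $S_0$-eigenspace. Put $E_+=P_aE$ and $E_-=P_a^*E$ for any $a\in\Lambda$. Both spaces are orthogonal to $E$, although they may coincide with each other. Let
\[
Q=\{a\in B(n,k):(a_1,\dots,a_m)\in\Lambda\}.
\]

\begin{theo}\label{th:block}
Fix $\eps>0$. Suppose that $n$ is large, $|k-\alpha n|\le\sqrt n$, and
\[
|Q|\ge(2+\eps)\dim E .
\]
Then, at a generic pair in $E\times E^*$, the system $\cL(n,k)$ has no nonzero flex in $E_-\times E_+^*$.
\end{theo}

\begin{proof}
The conclusion is a Zariski open condition, so one such pair suffices. We first find a pair with few flexes, and then remove them by a perturbation.

Write $N=N(n,k)$. By \eqref{eq:ratio}, $N=O(|Q|)$. Let $\ell=\lceil\log^2n\rceil$. Let $S_1$ be generated by $S_0$ and the label of $Z^{\otimes\ell}$ on the coordinates $m+1,\dots,m+\ell$. Thus $|S_1|=q|S_0|$, and every element of $S_1\setminus S_0$ has weight at least $\ell$. Choose $S\supset S_1$ by Lemma \ref{lem:code}, and choose an $S$-eigenspace $V\subset E$. Put $D=\dim V$.

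\smallskip\noindent
{\bf Step 1: splitting the measurements.}
The coset of $S_0^\perp$ containing $Q$ splits into $|S|/|S_0|$ cosets $\Gamma$ of $S^\perp$. All estimates below are uniform in $\Gamma$. Put $Q_\Gamma=Q\cap\Gamma$ and $M=|Q_\Gamma|$. For $a_0\in\Gamma$,
\[
M=\frac1{|S|}\sum_{s\in S}\sum_{a\in Q}\chi(a-a_0,s).
\]
For $s\in S_0$ the inner sum is $|Q|$. For the other $s$, apply Lemma \ref{lem:count}(A) to the balls $B(n-m,k-|a|)$, $a\in\Lambda$. These inner sums have total modulus
\[
O(n^2N)\bigl(|S_1|\vartheta^\ell+|S|\vartheta^{c_0n}\bigr)=o(N).
\]
Hence
\begin{equation}\label{eq:M}
M=(1+o(1))\frac{|Q||S_0|}{|S|}\ge(2+\eps-o(1))D .
\end{equation}

Write $r=r_{Q_\Gamma}$. This function is supported on $S^\perp$. It vanishes on $S_0\setminus\{0\}$ by the assumption on $\Lambda$. Lemma \ref{lem:count}(B) gives
\[
r(b)\le O(nM)\bigl(\vartheta^{|b|}+|S|\vartheta^{c_0n}\bigr).
\]
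A coset of $S$ contains at most $|S_1|$ elements of weight below $c_0n/2$, since any two of them differ by an element of $S_1$. Consequently,
\begin{equation}\label{eq:r}
\sum_{s\in S}r(s)=(1+o(1))M,\qquad
\sum_{s\in S}r(b+s)=O\bigl(n\vartheta^{\sqrt n}M\bigr)\quad(b\in S^\perp\setminus S).
\end{equation}

Let $\delta=\vartheta^{\sqrt n/2}$. Suppose $W$ lies in an $S$-eigenspace and has dimension $u\ge\delta D$. By Lemma \ref{lem:rank}, \eqref{eq:bessel}, \eqref{eq:M} and \eqref{eq:r},
\begin{equation}\label{eq:big}
\min\bigl(\rho_{Q_\Gamma}(W),\rho_{Q_\Gamma}(W^*)\bigr)\ge\frac{M}{1+o(1)+O(n\vartheta^{\sqrt n}D/u)}>2D .
\end{equation}

\smallskip\noindent
{\bf Step 2: a pair with few flexes.}
For $a\in\Gamma$, put $V_\Gamma^+=P_aV$ and $V_\Gamma^-=P_a^*V$. Then $E_\pm=\bigoplus_\Gamma V_\Gamma^\pm$. For $(x,z)\in V\times V^*$, consider
\[
T_\Gamma(x,z):\cK_{Q_\Gamma}\longrightarrow V_\Gamma^+\times(V_\Gamma^-)^*,\qquad A\longmapsto(Ax,zA).
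\]
Choose $(x_0,z_0)\in V\times V^*$ at which all these maps have maximal rank. Let $F$ be the space of flexes at $(x_0,z_0)$ that lie in $E_-\times E_+^*$.

For $(x',z')\in F$, the component $(x'_\Gamma,z'_\Gamma)\in V_\Gamma^-\times(V_\Gamma^+)^*$ annihilates the image of $T_\Gamma(x_0,z_0)$. If $A\in\ker T_\Gamma(x_0,z_0)$, Lemma \ref{lem:flanders} therefore gives
\[
z'_\Gamma Ax+zAx'_\Gamma=0\qquad\text{for all }(x,z)\in V\times V^* .
\]
Since $Ax'_\Gamma\in V$ and $z'_\Gamma A\in V^*$, both vectors vanish.

The kernel of $T_\Gamma(x_0,z_0)$ has codimension at most $2D$. So $\rho_{Q_\Gamma}\le2D$ on the space of all $x'_\Gamma$, and also on the space of all $z'_\Gamma$. By \eqref{eq:big}, each of these spaces has dimension below $\delta D$. Summing over $\Gamma$ gives
\begin{equation}\label{eq:F}
\dim F\le2\delta d .
\end{equation}

\smallskip\noindent
{\bf Step 3: test vectors.}
Put $m'=m+\ell$, $\cH'=\cH_{n-m'}$, $d'=\dim\cH'$, $B'=B(n-m',k-m')$ and $\cL'=\cK_{B'}$. By \eqref{eq:entropy}, $|B'|\ge e^{-O(\log^2n)}N\ge e^{-O(\log^2n)}d'$. We claim that every subspace $W\subset\cH'$ of dimension $u\le2q^{2m'}\delta d'$ satisfies
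\begin{equation}\label{eq:expand}
\rho_{B'}(W)\ge u,\qquad\rho_{B'}(W^*)\ge u .
\end{equation}
To see this, split the sum in Lemma \ref{lem:rank} at weight $j=\lceil n^{1/3}\rceil$. For $|b|\le j$, use $r_{B'}(b)\le|B'|$ and $|\tr(\Pi P_b)|\le u$. For $|b|>j$, use Lemma \ref{lem:count}(B) and \eqref{eq:bessel} with the trivial subgroup. Both ranks are then at least
\[
u\,\frac{|B'|}{d'}\Bigl(N(n,j)\frac u{d'}+(n+1)\vartheta^j\Bigr)^{-1}.
\]
Since $N(n,j)=e^{O(n^{1/3}\log n)}$, the expression in parentheses is at most $e^{-cn^{1/3}}$ for some $c>0$. This proves the claim.

Expand each $z'$ occurring in $F$ along a basis of the first factor of $\cH_n=\cH_{m'}\otimes\cH'$. Let $W_0\subset(\cH')^*$ be the span of all the resulting coefficients. By \eqref{eq:F}, $\dim W_0\le2q^{2m'}\delta d'$.

Given $W_{i-1}$, choose $\xi_i\in\cH'$ to maximize the rank of the map that sends $A\in\cL'$ to the functional $w\mapsto wA\xi_i$ on $W_{i-1}$. Put
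\[
W_i=\{w\in W_{i-1}:wA\xi_i=0\text{ for all }A\in\cL'\}.
\]
The rank in question is $\dim W_{i-1}-\dim W_i$. By Lemma \ref{lem:flanders}, every $A$ in the kernel satisfies $W_iA=0$. Together with \eqref{eq:expand}, this yields
\[
\dim W_i\le\rho_{B'}(W_i)\le\dim W_{i-1}-\dim W_i .
\]
So the dimension halves at each step, and $W_R=0$ for $R=\lfloor\log_2d\rfloor+1$.

The same argument for the vectors $x'$ gives $\zeta_1,\dots,\zeta_R\in(\cH')^*$. We conclude that no nonzero $(x',z')\in F$ satisfies
\begin{equation}\label{eq:test}
z'(y\otimes A\xi_i)=0,\qquad(y^*\otimes\zeta_iA)x'=0
\end{equation}
for all $y\in\cH_{m'}$, all $A\in\cL'$ and all $i\le R$.

\smallskip\noindent
{\bf Step 4: the perturbation.}
Write $E=U\otimes\cH'$ and $E_\pm=U_\pm\otimes\cH'$. We have $V\subset U_0\otimes\cH'$ for an $S_1$-eigenspace $U_0\subset U$. The codimension of $U_0$ in $U$ is at least $q^{\ell-1}\ge R$. Choose orthonormal vectors $f_1,\dots,f_R\in U$ orthogonal to $U_0$, and set
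\[
x_t=x_0+t\sum_if_i\otimes\xi_i\in E,\qquad z_t=z_0+t\sum_if_i^*\otimes\zeta_i\in E^* .
\]

Let $t\ne0$, and let $(x',z')\in E_-\times E_+^*$ be a flex at $(x_t,z_t)$. For $y\in U_+$ and $A\in\cL'$, the operator $K=yf_i^*\otimes A$ is $k$-local. We have $Kx_t=t\,y\otimes A\xi_i$, and $z_tK=0$ because $U_+\perp U$. So \eqref{eq:flex} gives the first equation of \eqref{eq:test} for $y\in U_+$. For $y\perp U_+$ that equation is automatic. The operators $f_iy^*\otimes A$ with $y\in U_-$ give the second equation in the same way.

Suppose there were such a flex of norm one for every $t\ne0$. A limit point as $t\to0$ would be a nonzero element of $F$ satisfying \eqref{eq:test}. This is impossible, so some $(x_t,z_t)$ is the required pair.
\end{proof}

\section{Proofs of Main Results}

We shall pass from $\cH_n$ to a subspace on which every operator is the compression of a $k$-local one. Fixing the state of one particle is too costly at first, because only a small fraction of the measurements would be available in Theorem \ref{th:block}. We therefore begin with a bounded number of steps that increase the number of measurements per dimension.

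Let $s\in G_w$ be the label of $Z^{\otimes w}$. For $\tau\in\Z_q$, the set $\{a\in G_w:\sum_ia_i'=\tau\}$ is a coset of $\langle s\rangle^\perp$. From each of its classes modulo $\langle s\rangle$, choose an element of least weight. Let $\Lambda_\tau$ be the set of chosen elements, and put $\sigma_\tau=q\,\mu_\alpha(\Lambda_\tau)$.

\begin{lem}\label{lem:gain}
As $w\to\infty$, we have $\sigma_\tau\to1$ for every $\tau$. Moreover, $\sigma_0>1$ for all large $w$.
\end{lem}

\begin{proof}
Write $\theta=\theta(\alpha)$ and $\beta=\beta(\alpha)$. By Fourier inversion, $q\,\mu_\alpha\{\sum_ia_i'=\tau\}$ equals $1+(q-1)\theta^w$ for $\tau=0$, and $1-\theta^w$ otherwise. An element $a$ that was not chosen satisfies $\mu_\alpha(a)\le\mu_\alpha(a+js)$ for some $0<j<q$. So these elements have total measure at most
\[
\sum_{j=1}^{q-1}\sum_a\sqrt{\mu_\alpha(a)\mu_\alpha(a+js)}=(q-1)\beta^w .
\]

It remains to show that $\beta<\theta$. By \eqref{eq:thetabeta},
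\[
\theta-\beta=1-2\alpha-2\sqrt{\frac{\alpha(1-\alpha)}{q^2-1}},
\]
which is positive exactly when $1-2\alpha>1/q$. Since $2^q>q+1$, we have
\[
h_q\Bigl(\frac{q-1}{2q}\Bigr)=\log(2q)-\frac1q\log(q+1)>\log q .
\]
As $h_q$ is increasing on $[0,1/2]$, it follows that
\begin{equation}\label{eq:alpha}
\alpha<\frac{q-1}{2q},
\end{equation}
which is the required inequality.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:main}]
We may take the least $k$ with $N(n,k)\ge(2+\eps)d$, so that $k=\alpha n+O(\log n)$. We first note that
\begin{equation}\label{eq:mono}
k_0(l)\le k\qquad\text{for }k\le l\le n .
\end{equation}
For $l\le2k$ this follows from $\alpha<1/2$. For $l\ge2k$ we have $N(l+1,k)\le2N(l,k)$, and hence $N(l,k)/q^l\ge N(n,k)/q^n\ge2$.

By Lemma \ref{lem:gain}, we can fix $w$, and then $J$, such that
\[
\sigma_0>1,\qquad(2+\eps)\min_\tau\sigma_\tau>2+\frac\eps2,\qquad\sigma_0^J\,\frac{q\alpha}{q^2-1}\ge2 .
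\]
Divide the first $m=Jw$ coordinates into $J$ blocks of length $w$. Let $s_j$ be the label of $Z^{\otimes w}$ on the $j$th block. Let $U_j\subset\cH_m$ be the common fixed space of $P_{s_1},\dots,P_{s_j}$, with $U_0=\cH_m$. For $k\le l\le n$, put
\[
E^{(l)}=U_J\otimes\cH_{l-m}\otimes e_0^{\otimes(n-l)}.
\]
Consider the chain
\[
E^{(k)}\subset\cdots\subset E^{(n)}=U_J\otimes\cH_{n-m}\subset\cdots\subset U_0\otimes\cH_{n-m}=\cH_n .
\]
We show by induction that the compression of $\cL(n,k)$ to each member has a certified vector. The compression to $E^{(k)}$ is the full matrix algebra, for which every nonzero vector is certified.

Let $E\subset E'$ be consecutive members. Then $E$ is the fixed space in $E'$ of one more operator, namely $Z$ on coordinate $l$ or $P_{s_j}$. The spectral projections of this operator are $k$-local. They give a decomposition $E'=\bigoplus_{\tau\in\Z_q}E_\tau$ with $E_0=E$. The compression of each $P_a$ shifts $\tau$ by a fixed amount. Hence a flex at a pair in $E\times E^*$ is a sum of flexes lying in the spaces $E_{-\tau}\times E_\tau^*$. By Lemma \ref{lem:lift}, it suffices to show that at a generic pair these vanish for each $\tau\ne0$.

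\smallskip\noindent
{\bf Case I:} $E=E^{(l-1)}$ and $E'=E^{(l)}$.
Discard the last $n-l$ factors. By \eqref{eq:mono}, the flexes under consideration are flexes of $\cL(l,k_0(l))$. Apply Theorem \ref{th:block} to this system, using the first $m$ coordinates and coordinate $l$ as the distinguished ones. Let $S_0$ be generated by $s_1,\dots,s_J$ and the label of $Z$ on coordinate $l$, and let $\Lambda=\Lambda_0^J\times\{(\tau,0)\}$. By \eqref{eq:ratio}, uniformly for $l\ge k$,
\[
\frac{|Q|}{\dim E}=(1+o(1))\,\frac{N(l,k_0(l))}{q^l}\,\sigma_0^J\,\frac{q\alpha}{q^2-1}\ge3 .
\]
So the theorem applies.

\smallskip\noindent
{\bf Case II:} $E=U_j\otimes\cH_{n-m}$ and $E'=U_{j-1}\otimes\cH_{n-m}$.
Apply Theorem \ref{th:block} to $\cL(n,k)$, with $S_0=\langle s_1,\dots,s_j\rangle$ and $\Lambda=\Lambda_0^{j-1}\times\Lambda_\tau$. This is allowed because
\[
\frac{|Q|}{\dim E}=(1+o(1))\,\frac{N(n,k)}{d}\,\sigma_0^{j-1}\sigma_\tau\ge2+\frac\eps2 .
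\]

Only finitely many pairs $(S_0,\Lambda)$ occur, so all the steps hold once $n$ is large. Thus $\cL(n,k)$ has a certified vector, and Lemma \ref{lem:crit} gives both assertions.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:exact}]
Suppose $N(n,k)\le2d-1$. Since $I$ is $k$-local, the measurements of unit vectors define a real-analytic map from $\mathbb{CP}^{d-1}$ into an affine space of dimension at most $2d-2$. By Theorem \ref{th:xu}, almost every pure state shares its measurements with another one. Hence $k_*(n)\ge k_0(n)$.

By \eqref{eq:ratio}, $N(n,k_0(n)+1)\ge(2\lambda-o(1))d$. So Theorem \ref{th:main} gives $k_*(n)\le k_0(n)+1$ for large $n$.

We next show that $\alpha$ is irrational. If $\alpha=a/b$ in lowest terms, its defining equation reads
\[
(q^2-1)^ab^b=q^ba^a(b-a)^{b-a}.
\]
Coprimality forces $b=q$. With $y=q-a$ we get $(q^2-1)^a=a^ay^y$. By \eqref{eq:alpha} and $a\ge1$, we have $y\ge3$ and $q+1<2y$. Let $p$ be a prime divisor of $y$. Since $\gcd(a,y)=1$, comparing exponents of $p$ shows that $p^y$ divides $(q-1)(q+1)$. Thus $p^y\le2(q+1)<4y$, which is impossible when $y\ge3$ and $p$ divides $y$.

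Finally, let $\mathcal X=\{n:k_*(n)>k_0(n)\}$, and suppose it is infinite. By Theorem \ref{th:main}, $N(n,k_0(n))/q^n\to2$ along $\mathcal X$. Assume that, for some fixed $a\ge1$, both $n$ and $n-a$ lie in $\mathcal X$ for infinitely many $n$. By \eqref{eq:ratio}, the differences $k_0(n)-k_0(n-a)$ are bounded, so they equal a constant $b$ along a subsequence. Then \eqref{eq:ratio} gives $(q(1-\alpha))^a\lambda^{-b}=1$. The definition of $\alpha$ says that $q(1-\alpha)=\lambda^\alpha$. So $a\alpha=b$, a contradiction. Hence the gaps of $\mathcal X$ tend to infinity, and $\mathcal X$ has density zero.
\end{proof}

\section{Additional Results for Recovery among Mixed States}

We now prove Theorem \ref{th:mixed}. The Hamiltonian is built from a Neumann series, like the dual certificate of Cand\`es and Recht \cite{CR}. Here the measurements are fixed, and all the randomness comes from the state. Throughout this section, $\eta=n^{-7}$ and $r=n^4$.

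For a real even function $\nu$ on $G_n$ with total sum $1$, put $f(b)=\sum_a\nu(a)\chi(a,b)$ and
\begin{equation}\label{eq:R}
\cR(Y)=\sum_bf(b)P_bYP_b^*=d\sum_a\nu(a)\tr(P_a^*Y)P_a .
\end{equation}
The two expressions agree because both send $P_a$ to $d^2\nu(a)P_a$. The map $\cR$ preserves Hermitian matrices and commutes with conjugation by each $P_a$. Let $\cE(Y)=\cR(Y)-Y$. Then $\cE(Y)_{i_1i_4}=\sum_{i_2,i_3}T_{i_1i_2i_3i_4}Y_{i_2i_3}$, where
\[
T_{i_1i_2i_3i_4}=\sum_{b\ne0}f(b)(P_b)_{i_1i_2}(P_b^*)_{i_3i_4}.
\]
A {\em flattening} of $T$ is a matrix obtained by dividing its four indices into nonempty sets of row indices and column indices.

\begin{lem}\label{lem:kernel}
There is such a $\nu$, supported on weights at most $\alpha n+O(\sqrt n\log^2n)$, for which every flattening of $T$ has operator norm at most $2\eta d$. It also satisfies $\|\cE(I)\|\le2\eta d$.
\end{lem}

\begin{proof}
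A rescaled Chebyshev polynomial $h$ of degree $k_1=O(\sqrt n\log n)$ satisfies $h(0)=1$ and $|h|\le\eta$ on $[1,n]$. Write $h(|b|)=\sum_a\nu_1(a)\chi(a,b)$. Then $\nu_1$ is supported on $B(n,k_1)$. By Parseval's identity and Cauchy--Schwarz,
\[
\|\nu_1\|_1\le L:=N(n,k_1)^{1/2}=e^{O(\sqrt n\log^2n)}.
\]
Choose the least $k_2$ and $k_3$ with $q^{k_2}\ge L/\eta$ and $N(n,k_3)\ge dL/\eta^2$. Let $\nu_2$ be the uniform probability measure on $G_{k_2}\subset G_n$, and let $\nu_3$ be the one on $B(n,k_3)$. Put $\nu=\nu_1*\nu_2*\nu_3$. Its support has weight at most $k_1+k_2+k_3$, which has the stated size by \eqref{eq:entropy}.

We have
\[
\max_{b\ne0}|f(b)|\le\eta,\quad\ \|\nu\|_\infty\le\frac\eta d,\quad\ \sum_bf(b)^2\le\eta^2d,\quad\ \Bigl\|\sum_a\nu(a)P_a\otimes P_a^*\Bigr\|\le\eta .
\]
The first bound comes from $h$. The next two follow from $\|\nu\|_\infty\le L/N(n,k_3)$ and $\sum_b f(b)^2\le d^2/N(n,k_3)$. For the last, note that
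\[
P_{a+b}\otimes P_{a+b}^*=(P_a\otimes I)(P_b\otimes P_b^*)(I\otimes P_a^*),
\]
and that $\sum_b\nu_2(b)P_b\otimes P_b^*$ is $q^{-k_2}$ times the unitary that swaps the two copies of $\cH_{k_2}$. So the norm is at most $Lq^{-k_2}$.

By orthogonality of the $P_b$, a flattening with one index on one side has norm $(d\sum_{b\ne0}f(b)^2)^{1/2}$. The flattening $(i_1i_2\,|\,i_3i_4)$ has norm $d\max_{b\ne0}|f(b)|$. The flattening $(i_1i_4\,|\,i_2i_3)$ is $\cE$ itself, with norm $\max_a|d^2\nu(a)-1|$. By \eqref{eq:R}, the flattening $(i_1i_3\,|\,i_2i_4)$ has norm at most $1+d\|\sum_a\nu(a)P_a\otimes P_a^*\|$. All of these are at most $\eta d+1\le2\eta d$. Finally, $\cE(I)=(d^2\nu(0)-1)I$.
\end{proof}

Fix this $\nu$. Let $g,g',g''$ be independent circular complex Gaussian vectors with covariance $I/d$. Write $\|\cdot\|_p$ for the $L^p$ norm of the Euclidean or operator norm, and $D$ for the real derivative. We use three standard inequalities, for $p\geq2$.
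\begin{itemize}
\item[(G1)] The Maurey--Pisier inequality \cite{Pis}: for a polynomial map $\Phi$ into a finite-dimensional normed space, $\|\Phi(g)-\E\Phi(g)\|_p\le\frac\pi2\|D\Phi(g)g'\|_p$.
\item[(G2)] For real-linear maps $\Phi$ and $K$, we have $\|\Phi(Kg)\|_p\le\|K\|\,\|\Phi(g)\|_p$. This follows from Jensen's inequality, since $\|K\|g$ is distributed as $Kg$ plus an independent centered Gaussian vector.
\item[(G3)] The noncommutative Khintchine inequality \cite[Section 9.8]{Pis2}: for independent standard Gaussians $\gamma_i$ and matrices $M_i$ with at most $e^p$ rows and columns, $\|\sum_i\gamma_iM_i\|_p$ is at most $C\sqrt p$ times the larger of the norms of the block row and the block column formed by the $M_i$.
\end{itemize}

Define real-bilinear maps, with values in the real-linear operators on $\cH_n$, by
\[
\cB_1(u,v)y=\cE(uv^*+vu^*)y,\qquad\cB_2(u,v)y=\cE(uy^*+yu^*)v .
\]
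Each $\cB_i(g',g'')$ is a sum of two linear or antilinear operators. Their matrices are obtained by contracting two indices of $T$ with independent Gaussian vectors. Apply (G3) to the first of these vectors, and then apply it to the resulting block row and block column, as in \cite{HP}. The four matrices that appear are flattenings of $T$. Each vector contributes a normalizing factor $d^{-1/2}$. So Lemma \ref{lem:kernel} gives
\begin{equation}\label{eq:chaos}
\|\cB_i(g',g'')\|_r\le Cr\eta\qquad(i=1,2).
\end{equation}

Call a real polynomial map $v:\cH_n\to\cH_n$ {\em equivariant} if it commutes with all unimodular multiples of the $P_a$.

\begin{lem}\label{lem:poly}
Let $v=v(g)$ be equivariant, and let $1/p=1/s+1/r$ with $p\ge2$ and $s\le\infty$. Then
\[
\|\cB_i(v,g)\|_p\le Cr\eta\,\|Dv\|_s\qquad(i=1,2),
\]
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Equivariance gives $\E v=0$, $\E(v\otimes g)=0$ and $\E(vg^*)=(c/d)I$. By (G1), $|c|\le\|v\|_2\le\frac\pi2\|Dv\|_s$. Hence $\E\cB_1(v,g)=2\Re(c)\cE(I)/d$ has norm at most $4\eta|c|$. Also $\E\cB_2(v,g)=0$, since $\tr P_b=0$ for $b\ne0$.

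By (G1), it remains to bound $\|\cB_i(Dv(g)g',g)\|_p$ and $\|\cB_i(v(g),g')\|_p$. For the first, apply (G2) conditionally on $g$, and then H\"older's inequality. This gives the bound $\|Dv\|_s\|\cB_i(g',g)\|_r$. For the second, apply (G1) conditionally on $g'$, using $\E v=0$. Then (G2) and H\"older's inequality give the bound $\frac\pi2\|Dv\|_s\|\cB_i(g'',g')\|_r$. Now use \eqref{eq:chaos}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:mixed}]
Take $x=g/\|g\|$. Define equivariant maps by $v_0=g$ and $v_{j+1}=\cB_2(g,g)v_j$. The product rule gives
\[
Dv_{j+1}=\cB_2(g,g)Dv_j+\cB_2(v_j,g)+\cB_1(v_j,g).
\]
Lemma \ref{lem:poly} with $s=\infty$ shows that $\|\cB_2(g,g)\|_r\le Cr\eta$. Put $p_j=r/(j+1)$, and note that $3Cr\eta\le n^{-2}$ for large $n$. By induction, using Lemma \ref{lem:poly} and H\"older's inequality,
\[
\|Dv_j\|_{p_j}\le n^{-2j},\qquad\|\cB_1(v_j,g)\|_{p_{j+1}}\le n^{-2j-2}\qquad(0\le j\le n^2).
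\]
All these exponents are at least $n$. By Markov's inequality and the concentration of $\|g\|$, the following hold with probability at least $1-e^{-n}$:
\[
\bigl|\|g\|^2-1\bigr|\le\frac1n,\qquad\|\cB_2(g,g)\|\le\frac1n,\qquad\|\cB_1(v_j,g)\|\le n^{-2j-1}\quad(j\le n^2).
\]

On this event $\|v_j\|\le n^{-j}\|g\|$ for all $j$. So the series $v=\sum_{j\ge0}(-\|g\|^{-2})^jv_j$ converges, and
\[
\|g\|^2v+\cB_2(g,g)v=\|g\|^2g,\qquad\|v-g\|=O(1/n).
\]
For $j>n^2$ we use the trivial bound $\|\cB_1(v_j,g)\|\le2d^2\|v_j\|\|g\|$. Summing over all $j$ then gives $\|\cB_1(v,g)\|=O(1/n)$.

Now put
\[
Y=\cR(vg^*+gv^*)=vg^*+gv^*+\cB_1(v,g).
\]
By \eqref{eq:R} and Lemma \ref{lem:kernel}, $Y$ is a $k$-local Hamiltonian. It satisfies $\|Y-2xx^*\|=O(1/n)$, and
\[
Yg=\|g\|^2v+(v^*g)g+\cB_2(g,g)v=\kappa g,\qquad\kappa=\|g\|^2+v^*g .
\]
The eigenvalue $\kappa$ is real and equals $2+O(1/n)$. Thus $H=I-Y/\kappa$ has the stated properties.

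For large $n$, the operator $H$ is positive semidefinite with kernel $\C x$. A density matrix $\varrho$ with the same $k$-body marginals as $x$ satisfies $\tr(H\varrho)=0$. Hence $\varrho=xx^*$.
\end{proof}

\begin{remark}{\rm
Theorem \ref{th:mixed} concerns most states, and we do not claim that its exceptional set is null. Suppose that all $k$-body marginals of a unit vector $x$ are maximally mixed. For every unit vector $y$ near $x$, the orthogonal projection of $yy^*$ onto $\cL(n,k)$ is close to $I/d$. It is therefore a mixed state with the marginals of $y$. So the exceptional set has positive measure whenever such an $x$ exists. Among pure states this obstruction does not arise.}
\end{remark}

\end{document}
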